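\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}

\begin{document}

\title{Regularity of Lagrangian cobordisms is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether an exact Lagrangian cobordism in the symplectisation of the standard contact $3$-sphere is regular, even when its ends are two fixed Lagrangian fillable knots. The same holds for decomposability. We also prove that no algorithm recognises the Weinstein cobordisms among four-dimensional Liouville cobordisms, or the Weinstein manifolds among Liouville manifolds of any given even dimension at least twelve. The main tool is a Lagrangian annulus in $S^1\times B^3$ that can be grafted onto a cobordism along any loop in its complement. Grafting along a null-homotopic loop preserves the Hamiltonian isotopy class, whereas grafting along a suitable loop of infinite order destroys regularity.
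\end{abstract}

\subjclass[2020]{Primary 53D12; Secondary 57K33, 20F10}
\keywords{Regular Lagrangian cobordism, decomposable Lagrangian cobordism, Weinstein cobordism, word problem}

\maketitle

\section{Introduction and main results}

A Liouville cobordism is Weinstein when its Liouville vector field is gradient-like for a Morse function. It is then assembled from standard handles of index at most half the dimension, and most computations in symplectic topology start from these handles \cite{CE,Eli}. McDuff \cite{McD} and Geiges \cite{Gei} found Liouville domains whose homology rules out a Weinstein structure, and Xu \cite{Xu} recently gave an example in which the obstruction is not topological. In the other direction, Eliashberg--Ogawa--Yoshiyasu \cite{EOY} showed that the homotopy type is the only obstruction for products with $\C$. One would like a general criterion.

The corresponding notion for Lagrangians is due to Eliashberg--Ganatra--Lazarev \cite{EGL}. An exact Lagrangian cobordism $L$ in a Weinstein cobordism is \emph{regular} if some homotopy of the Weinstein structure, during which $L$ stays exact Lagrangian, makes the Liouville vector field tangent to $L$. In the symplectisation of $(S^3,\xi_{st})$ the basic examples are the \emph{decomposable} cobordisms of \cite{EHK}. Up to Hamiltonian isotopy, these are the concatenations of traces of Legendrian isotopies, births of standard unknots and Legendrian surgeries. They are regular by Conway--Etnyre--Tosun \cite{CET}; see also \cite{Bre}. Casals \cite{Cas} has shown that the converse fails.

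Lagrangian caps \cite{EM,Lin} are never regular. Using the approximation theorem of \cite{DR}, Dimitroglou Rizell and Golovko constructed non-regular concordances, first between stabilised knots \cite{DRG1} and then between Lagrangian fillable knots \cite{DRG2}. Further non-decomposable examples are due to Golovko \cite{Gol} and Guadagni \cite{Gua}, and regularity of Lagrangian discs is studied by Breen--Roy--Wang \cite{BRW}. The introduction of \cite{DRG2} points to two general problems behind these results: to find a mechanism that tells whether a given Lagrangian is regular, and to find one that tells whether a Weinstein structure exists.

We show that neither problem has an algorithmic solution. Fix a finitely presented group $P$ with unsolvable word problem, list the words $u_1,u_2,\dots$ in its generators, and put
\[
\mathcal S=\{k \mid u_k=1 \text{ in } P\}.
\]
No algorithm decides membership in $\mathcal S$. The way in which a Lagrangian is handed to an algorithm is described in Section \ref{sec:effective}.

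\begin{theorem}\label{thm:main}
There are Lagrangian fillable Legendrian knots $\Lambda_\pm\subset(S^3,\xi_{st})$, a decomposable cobordism $L_0$ from $\Lambda_-$ to $\Lambda_+$, and a computable sequence $L_1,L_2,\dots$ of connected orientable exact Lagrangian cobordisms from $\Lambda_-$ to $\Lambda_+$ in $\R\times S^3$ with the following properties.
\begin{enumerate}
\item If $k\in\mathcal S$, then $L_k$ is Hamiltonian isotopic to $L_0$.
\item If $k\notin\mathcal S$, then $\pi_1(S^3\setminus\Lambda_+)\to\pi_1((\R\times S^3)\setminus L_k)$ is not surjective. Consequently $L_k$ is not regular, not decomposable and not ribbon.
\end{enumerate}
\end{theorem}

\begin{corollary}
No algorithm decides whether an exact Lagrangian cobordism from $\Lambda_-$ to $\Lambda_+$ is regular. The same is true with ``decomposable'' or ``ribbon'' in place of ``regular''.
\end{corollary}

Non-regularity is detected in \cite{DRG2} by Agol's theorem \cite{Ago}, whose proof compares the representation varieties of the two knot groups with that of the complement of the concordance. Our construction also gives non-regular concordances that no such comparison can detect.

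\begin{theorem}\label{thm:linear}
There are two Lagrangian concordances $L$ and $L'$ in $\R\times S^3$ with the same Lagrangian fillable ends, such that $L$ is decomposable, $L'$ is not regular, and there is a homomorphism
\[
\pi_1((\R\times S^3)\setminus L)\longrightarrow\pi_1((\R\times S^3)\setminus L'),
\]
compatible with both ends, which induces a bijection on $\operatorname{Hom}(\,\cdot\,,G)$ for every linear group $G$.
\end{theorem}

Our last result concerns other ambient manifolds and the existence of Weinstein structures.

\begin{theorem}\label{thm:weinstein}
There are computable sequences of each of the following kinds.
\begin{enumerate}
\item Lagrangian concordances with fixed ends in a fixed four-dimensional Weinstein cobordism, the $k$-th of which is regular if and only if $k\in\mathcal S$.
\item Liouville cobordisms between two fixed Stein fillable contact $3$-manifolds, the $k$-th of which is homotopic to a Weinstein cobordism if $k\in\mathcal S$, and is not even diffeomorphic to one if $k\notin\mathcal S$.
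\item For every $n\ge6$, Liouville domains of dimension $2n$, the $k$-th of which has completion symplectomorphic to a Weinstein manifold if $k\in\mathcal S$, and is not even homotopy equivalent to a $2n$-dimensional Weinstein manifold if $k\notin\mathcal S$.
\end{enumerate}
\end{theorem}

\begin{remark}
The cobordisms of Theorem \ref{thm:main} have positive genus, and we do not prove undecidability for concordances in $\R\times S^3$ itself. The negative end is essential for our method, which says nothing about fillings or closed Lagrangians. The obstructions that we use are topological. The symplectic work lies in showing that the Lagrangian is regular whenever the obstruction vanishes.
\end{remark}

Reductions from the word problem have a long history in topology; see \cite{NW} for knots and \cite{Sei} for isomorphisms of Liouville domains. The difficulty in our setting is the following. By \cite{DR}, a totally real concordance becomes Lagrangian after enough stabilisations of its ends, but their number depends on the concordance. We must fix the ends once and for all, and then realise by Lagrangian isotopies smooth isotopies whose complexity has no computable bound. We do so by using stabilisations only once, to build a single Lagrangian annulus $B\subset S^1\times B^3$. This annulus is knotted, but it becomes Hamiltonian trivial when $S^1\times B^3$ is placed in $\R^4$. A Liouville flow squeezes the knotted part of $B$ into any neighbourhood of the core circle without moving the ends. All the unbounded complexity is then carried by a loop, and for loops in a symplectic four-manifold homotopy implies isotropic isotopy. As in \cite{DRG2}, a Legendrian Whitehead double makes the ends fillable. Part (3) of Theorem \ref{thm:weinstein} is independent of this construction and is deduced from \cite{EOY}.

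\section{Regular cobordisms and the fundamental group}

We identify the symplectisation of $(S^3,\xi_{st})$ with $\R^4\setminus\{0\}$, so that the negative end is at the origin. The cylinder over $A\subset S^3$ becomes $\cone(A)=\{ta\mid t>0,\ a\in A\}$. Our Hamiltonians have compact support and are constant near $0$, so that their flows are the identity near both ends.

We use the following observation repeatedly. Suppose that a Lagrangian isotopy of $L$ is supported in a compact annulus that separates the negative end from the rest of $L$. Then it is induced by a Hamiltonian isotopy. Indeed, its velocity is a closed one-form supported in the annulus. This form has a primitive that vanishes above the annulus and is constant below it, and the primitive extends to the required Hamiltonian. Regularity is invariant under Hamiltonian isotopy, since the Weinstein structure can be carried along.

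Recall that a cobordism in $\R\times S^3$ is \emph{ribbon} if, after a compactly supported smooth isotopy, the $\R$-coordinate is a Morse function on it without local maxima. The next lemma is a version of an observation of Gordon \cite{Gor}; compare \cite{DRG1,DRG2}.

\begin{lemma}\label{lem:onto}
Let $W$ be a connected four-dimensional Weinstein cobordism with connected positive boundary. Let $L\subset W$ be a regular Lagrangian cobordism, possibly empty. Then $\pi_1(\partial_+W\setminus L)\to\pi_1(W\setminus L)$ is surjective. The same holds for a ribbon cobordism in $\R\times S^3$.
\end{lemma}

\begin{proof}
Take a Weinstein structure whose Liouville field is tangent to $L$. The stable manifolds of its zeros are isotropic, so they have dimension at most two. A generic loop in $W\setminus L$ based on $\partial_+W$ misses them. The flow preserves the complement of $L$ and carries this loop into $\partial_+W$.

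In the ribbon case, the complement is built from its positive end by attaching a $2$-handle for each saddle and a $3$-handle for each minimum.
\end{proof}

\section{Decomposable fillings and the word problem}

A \emph{Wirtinger presentation} has finitely many generators $x_1,\dots,x_n$ and finitely many relations of the form $x_i=gx_jg^{-1}$, where $g$ is any word and $i=j$ is allowed. The following realisation is standard; compare \cite{EL}.

\begin{lemma}\label{lem:wirt}
Let $\Gamma$ have a Wirtinger presentation and abelianisation $\Z$. Then some Legendrian knot $K$ has a connected orientable decomposable filling $F$ with $\pi_1(\R^4\setminus F)\cong\Gamma$, the generators being meridians. If there are $n$ generators and $n-1$ relations, then $F$ can be taken to be a disc.
\end{lemma}

\begin{proof}
Begin with $n$ births. The complement of the resulting discs, like that of their boundary, has free fundamental group on the meridians $x_i$. For each relation $x_i=gx_jg^{-1}$ choose an arc representing $g$ from the $i$-th unknot to the $j$-th, these arcs being disjoint. Approximate the arcs by Legendrian arcs, drag a cusp along each of them, and perform a Legendrian surgery at the far end. After a Reidemeister I move if needed, the surgery respects orientations. Smoothly we have attached a band along each arc. However it is twisted, the band adds exactly the corresponding relation.

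The surface is connected because the abelianisation is $\Z$, and it is a disc if there are $n-1$ bands. If the boundary is disconnected, we join its components by further bands. Any two meridians are already conjugate, so these bands can be chosen to add only relations that already hold.
\end{proof}

We need the Adian--Rabin construction in the following form.

\begin{theorem}[{\cite[Lemma 3.6]{Mil}}]\label{thm:rabin}
From a finite presentation of a group $G$ and a word $u$ one can compute, by adding finitely many generators and relations, a presentation of a group $G_u$ that is normally generated by $u$. If $u\ne1$ in $G$, then $G\to G_u$ is injective.
\end{theorem}

\begin{lemma}\label{lem:group}
There are a group $\Gamma$ with a Wirtinger presentation and abelianisation $\Z$, and a computable sequence of words $w_k\in[\Gamma,\Gamma]$, such that $w_k=1$ if $k\in\mathcal S$ and $w_k$ has infinite order if $k\notin\mathcal S$.
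\end{lemma}

\begin{proof}
By Theorem \ref{thm:rabin}, the free product $P*\langle e\rangle$ embeds in a finitely presented group $G$ that is normally generated by $e$. Thus $G$ has a finite presentation $\langle x_1,\dots,x_n\mid r_1,\dots,r_l\rangle$ in which $x_i=g_ix_1g_i^{-1}$ for some words $g_i$. Following an idea of Simon \cite{Sim}, put
\[
\Gamma=\langle x_1,\dots,x_n\mid x_i=g_ix_1g_i^{-1},\ \ x_i=r_jx_ir_j^{-1}\ \text{ for all } i,j\rangle .
\]
The kernel of $\Gamma\to G$ is central. Write $u_k$ and $e$ as words in the $x_i$, and let $w_k=[u_k,e]\in\Gamma$. If $k\in\mathcal S$, then $u_k$ is central and $w_k=1$. Otherwise the image of $w_k$ has infinite order in $P*\langle e\rangle\subset G$.
\end{proof}

\section{Approximating annuli of revolution}\label{sec:rev}

Write $\zeta=|\zeta|e^{2\pi i\theta}\in\C$ and $I=\pi|\zeta|^2$. The half-space
\[
\{(s,z,\zeta)\in(0,\infty)\times\R\times\C\},\qquad \lambda=s\,dz+I\,d\theta,
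\]
is the symplectisation of the standard contact $\R^3$. Its Liouville flow rescales $s$ and $I$, and fixes $z$ and $\theta$. Since this $\R^3$ is contactomorphic to $S^3$ minus a point, we regard the half-space as an open cone in $\R^4$. The axis $\rho=\{z=0,\ \zeta=0\}$ is a ray.

Let $c>0$, and let $h\colon(0,\infty)\to\R$ be smooth with $h(s)\ge cs$, equality holding outside an interval $[s_1,s_2]\subset(0,\infty)$. The annulus of revolution
\[
A_h=\{z=0,\ I=h(s)\}
\]
is conical for $s\notin[s_1,s_2]$. Approximations of annuli by Lagrangian concordances go back to \cite{DR}. We give a direct construction for $A_h$, because we need to know the Hamiltonian isotopy class of the result.

\begin{proposition}\label{prop:rev}
Let $\mathcal U$ be a tubular neighbourhood of $A_h$ with conical ends. Let $O$ be an open ball centred at $0$ that contains $\{z=0,\ I\le h(s),\ s\le s_2\}$. There are a Legendrian knot $\Lambda_0$ and a Hamiltonian diffeomorphism $\chi$ supported in $O$, such that $\chi(\cone\Lambda_0)$ lies in $\mathcal U$ and is smoothly isotopic to $A_h$ in $\mathcal U$ through annuli that are conical for $s\notin[s_1,s_2]$.
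\end{proposition}

\begin{proof}
Choose $m>\sup|h'|$ and put $b_-(s)=ms$ and $b_+(s)=ms+h(s)$. Both functions are positive and have positive derivative. Let $\delta>0$ be small.

Cut $\R/\Z$ into an even number of short intervals, labelled $+$ and $-$ alternately. Choose smooth functions $g_\pm\colon\R\to\R$ such that $g_\pm(\theta)-\theta$ is $1$-periodic and smaller than $\delta$ in absolute value, and such that $g_\pm$ is constant near each interval labelled $\mp$. Over an interval labelled $\pm$, consider the arc $(\theta,0,g_\pm(\theta))$ in the contact space $(\R^3_{\theta,y,f},\,df-y\,d\theta)$. It is Legendrian near its endpoints. By a $C^0$-small smooth isotopy over the interior of the interval, fixed near the endpoints, deform it into an embedded Legendrian arc $(\theta,y_\pm,f_\pm)$; see \cite{Etn}. Along this arc let $f_\mp$ be the constant value of $g_\mp$, and let $y_\mp=0$.

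Joining the arcs gives a circle carrying functions $\theta$, $y_\pm$ and $f_\pm-\theta$, the first of which has values in $\R/\Z$, such that
\[
df_\pm=y_\pm\,d\theta,\qquad |y_\pm|<\delta,\qquad |f_\pm-\theta|<\delta .
\]
Map the product of $(0,\infty)$ with this circle into the half-space by keeping $s$ and $\theta$ and setting
\begin{equation}\label{eq:annulus}
\begin{aligned}
z&=b_+'(s)(f_+-\theta)-b_-'(s)(f_--\theta),\\
I&=h(s)-b_+(s)y_++b_-(s)y_- .
\end{aligned}
\end{equation}
Call the image $H_h$. We have $|z|\le3m\delta$ and $|I-h|\le\delta(1+2m/c)h$. For small $\delta$ it follows that $I>0$ and $H_h\subset\mathcal U$.

The function $F=b_+(f_+-\theta)-b_-(f_--\theta)$ satisfies $dF=z\,ds-I\,d\theta$, because $b_+-b_-=h$. Hence $\lambda$ pulls back to $d(sz-F)$, and $H_h$ is Lagrangian. For fixed $s$ and over an interval labelled $\pm$, formula \eqref{eq:annulus} expresses $(\theta,I,z)$ as an affine function of $(\theta,y_\pm,f_\pm)$. This function is invertible since $b_\pm>0$ and $b_\pm'>0$. Therefore $H_h$ is embedded. It is conical wherever $h(s)=cs$.

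The embeddedness argument did not use that the arcs are Legendrian. If we undo the small isotopies of the arcs, \eqref{eq:annulus} therefore gives a smooth isotopy from $H_h$ to a graph over the $(s,\theta)$-cylinder. Linear interpolation takes this graph to $A_h$.

Finally, keep $m$ and the arcs fixed, and replace $h$ by $(1-\tau)cs+\tau h(s)$ for $\tau\in[0,1]$. This gives a Lagrangian isotopy, supported where $s\in[s_1,s_2]$, from a Lagrangian cone $\cone\Lambda_0$ to $H_h$. For small $\delta$ it takes place in $O$, so it is induced by a Hamiltonian isotopy supported in $O$.
\end{proof}

\section{The model annulus}\label{sec:model}

Choose unitary coordinates $(q,p,x,y)$ on $\R^4$, with $\omega=dq\wedge dp+dx\wedge dy$, in which $\rho$ is the positive $x$-axis. Put
\[
C=\{x\ge0,\ q^2+p^2+y^2\le x^2\},\qquad V=\R/\Z\times\{p^2+x^2+y^2\le r^2\}.
\]
Here $q$ is the coordinate on $\R/\Z$, the form on $V$ is given by the same formula, and $0<r<1/8$. We call $\R/\Z\times\{0\}$ the \emph{core} of $V$, and $\{|q|\le1/4\}$ the \emph{chart}.

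Close up the segment $|q|\le1/4$ of the $q$-axis to an embedded circle in the $(q,p)$-plane. Take an area-preserving parametrisation of a thin annulus around it, and multiply by the identity in $(x,y)$. For small $r$ we obtain a symplectic embedding $j_0\colon V\to\R^4$ that is the identity on the chart, and whose image meets $C$ only in the chart. We use $j_0$ to regard $V$ as a subset of $\R^4$.

Let $t$ be the loop $\R/\Z\times\{(0,-r,0)\}$ in $\partial V$, based at $q=0$. Suppose that $U\subset S^3\cap\Int C$ is an unknotted solid torus. The group $\pi_1(\partial V\setminus\cone U)$ is then free on $t$ and the meridian $\mu$ of $U$, which we base by a path in the chart.

\begin{proposition}\label{prop:model}
There are a smoothly unknotted Legendrian knot $\Lambda_0$, a closed tubular neighbourhood $U\subset S^3\cap\Int C$ of $\Lambda_0$, and a Hamiltonian diffeomorphism $\Phi$ of $\R^4$ with the following properties.
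\begin{enumerate}
\item $\Phi$ fixes the points of $\cone U$ of norm at least $r/2$, and maps all other points of $\cone U$ into $\Int V$.
\item Let $\mathcal N=V\cap\Phi(\cone U)$. Then $\pi_1(V\setminus(\mathcal N\cup\{0\}))$ is free on $t$ and one further element $\nu$, and in this group
\[
\mu=g^{-1}\nu g,\qquad g=\nu^{-1}t\nu t^{-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the coordinates of Section \ref{sec:rev}, consider the three-ball
\[
D=\{z=0,\ (s-s_0)^2+|\zeta|^2\le s_0^2/4\}.
\]
Take $s_0$ so small that $D$ lies in the open ball $O$ of radius $r/4$. The ray $\rho$ meets the sphere $\Sigma=\partial D$ in two poles. Let $\rho_-$ be the closed segment from $0$ to the lower pole, and let $\rho_+$ be the part of $\rho$ that starts at the upper pole. The group $\pi_1(V\setminus\Sigma)$ is free on $t$ and the meridian $\nu$ of $\Sigma$, based by a path in the chart that avoids $D$.

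Replace a short subarc of $\rho_+\cap O$, away from the pole, by an arc in $\Int V\setminus(\Sigma\cup\rho_-)$, so as to obtain an embedded ray $\beta$. Choose the new arc so that going down $\rho_+$ and coming back up $\beta$ represents $g$.

The exponent sum of $\nu$ in $g$ is zero, so $g$ is trivial in $\pi_1(\R^4\setminus(\Sigma\cup\rho_-))=\Z$. A generic homotopy of arcs in a four-manifold is an isotopy. Thus $\rho_+$ is isotopic to $\beta$ in $\R^4$, by an isotopy that moves only the chosen subarc and keeps it away from $\Sigma\cup\rho_-$. This isotopy is induced by a Hamiltonian. Indeed, the velocity prescribes the differential of the Hamiltonian along the moving ray, and integrating from infinity prescribes its values there. These values are constant near the upper pole, and we extend the Hamiltonian by that constant near $\Sigma\cup\rho_-$. We obtain a Hamiltonian diffeomorphism $\varphi$ with $\varphi(\rho_+)=\beta$. It is the identity near $\Sigma\cup\rho_-$ and near $\rho\setminus O$.

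For small $c>0$, let $h\ge cs$ be a smoothing of
\[
\max\big\{cs,\ \pi\big(s_0^2/4-(s-s_0)^2\big)\big\}.
\]
Then $A_h$ consists of $\Sigma$, with two small discs around the poles removed, and of thin tubes along $\rho_-$ and $\rho_+$. Take $c$ and a tubular neighbourhood $\mathcal U$ of $A_h$ so small that the ends of $\mathcal U$ lie in $\Int C$, and that $\varphi$ fixes the points of $\mathcal U$ of norm at least $r/2$ and maps the others into $\Int V$. Let $\Lambda_0$ and $\chi$ be given by Proposition \ref{prop:rev}, and put $\Phi=\varphi\circ\chi$. The knot $\Lambda_0$ is isotopic to an end of $A_h$, so it is smoothly trivial. If $U$ is thin enough, then $\chi(\cone U)\subset\mathcal U$, and (1) follows.

By Proposition \ref{prop:rev}, we may compute the group in (2) using the annulus $\varphi(A_h)$. It consists of the twice punctured sphere $\Sigma$ and thin tubes along $\rho_-$ and $\beta$. Removing regular neighbourhoods of these two arcs does not change $\pi_1(V\setminus\Sigma)$. In the neighbourhood of $\rho_-$ the annulus is the cone on an unknot. In the neighbourhood $B^3\times[0,1]$ of $\beta\cap V$ it is the product of an unknot with $[0,1]$. In both cases its complement deformation retracts onto the region along which it is glued back. So the group is still free on $t$ and $\nu$. The meridian $\mu$ on $\partial V$ is the meridian at the upper pole transported along $\beta$, which is $g^{-1}\nu g$.
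\end{proof}

\begin{lemma}\label{lem:proper}
The elements $t$ and $\mu=g^{-1}\nu g$ freely generate a proper subgroup of the free group $\langle t,\nu\rangle$.
\end{lemma}

\begin{proof}
We may replace $\mu$ by $\mu_1=t^{-1}\mu t$, whose powers are $\mu_1^i=\nu^{-1}t^{-1}\nu^it\nu$. No cancellation occurs in an alternating product of non-zero powers of $t$ and $\mu_1$. Such a product therefore contains a letter $t^{\pm1}$, and is equal neither to $1$ nor to $\nu$.
\end{proof}

From now on $\Lambda\subset\Int U$ is the Legendrian Whitehead double of $\Lambda_0$. It has an exact Lagrangian filling of genus one, by Bourgeois--Sabloff--Traynor \cite[Proposition 5.1]{BST}; see \cite[Section 2]{DRG2}. Our \emph{model annulus} is
\[
B=V\cap\Phi(\cone\Lambda).
\]
It is a satellite in the sense of \cite{CNS}, and it agrees with $\cone\Lambda$ near $0$ and near $\partial V$.

\begin{lemma}\label{lem:mu}
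Let $\Pi=\pi_1(S^3\setminus\Lambda)$. The meridian $\mu$ of $U$ lies in the commutator subgroup $\Pi'$ and has infinite order in $\Pi'/\Pi''$.
\end{lemma}

\begin{proof}
Smoothly, $\Lambda$ is the ${\tt tb}(\Lambda_0)$-twisted Whitehead double of the unknot. It has a genus one Seifert surface $S\subset U$ whose Seifert matrix has determinant $\pm{\tt tb}(\Lambda_0)$. This is non-zero by Bennequin's inequality. Hence $H_1(S^3\setminus S;\mathbb Q)$ injects into the rational Alexander module $(\Pi'/\Pi'')\otimes\mathbb Q$. The curve $\mu$ lies in $S^3\setminus S$ and links the core of one band of $S$ once, so its class is non-zero.
\end{proof}

\section{Grafting along a loop}\label{sec:graft}

Fix an open ball $\Omega\subset\R^4$, centred at $0$, that contains $V$ and the support of the Hamiltonian generating $\Phi$. Let $M$ be a connected symplectic four-manifold containing $\Omega$, with a fixed symplectic trivialisation of $TM$. Let $L\subset M\setminus\{0\}$ be a properly embedded Lagrangian surface with $L\cap\Omega=\cone\Lambda\cap\Omega$. We write
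\[
G(L)=\pi_1\big(M\setminus(L\cup\{0\})\big),
\]
with base point in the contractible set $\Omega\setminus C$. The meridian of $U$ gives an element $\mu\in G(L)$.

\begin{proposition}\label{prop:graft}
Given a loop representing $w\in G(L)$, one can replace an annulus of $L$ near the negative end so as to obtain an embedded Lagrangian $L[w]$ with the following properties.
\begin{enumerate}
\item If $w=1$, then $L[w]$ is Hamiltonian isotopic to $L$.
\item We have
\[
G(L[w])=\langle\, G(L),\nu\mid\mu=g^{-1}\nu g\,\rangle,\qquad g=\nu^{-1}w\nu w^{-1}.
\]
The map $G(L)\to G(L[w])$ is compatible with the inclusions of the negative end, of the other ends of $M$, and of $\partial M$.
\item If $\mu$ and $w$ generate a free group of rank two, then this map is not surjective.
\end{enumerate}
\end{proposition}

\subsection{The construction}
Choose $a\colon\R/\Z\to\R$ with $a(q)=q/2$ for $|q|\le1/4$ and $a'\le1/2$ everywhere. The vector field
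\[
a(q)\,\partial_q+(1-a'(q))\,p\,\partial_p+\tfrac12(x\,\partial_x+y\,\partial_y)
\]
on $V$ is Liouville and points outwards along $\partial V$. Let $\psi_T\colon V\to V$ be its flow for time $-T$, where $T\ge0$, and let $V_T=\psi_T(V)$. The sets $V_T$ shrink to the core as $T\to\infty$. On the chart, $\psi_T$ is multiplication by $e^{-T/2}$. A trajectory through a point of $C$ remains in the chart for as long as it remains in $V$. Consequently
\[
\psi_T(V\cap\cone\Lambda)=V_T\cap\cone\Lambda,
\]
and $\psi_T(B)$ is a Lagrangian annulus that agrees with $\cone\Lambda$ near $0$ and near $\partial V_T$.

By a \emph{framed loop} we mean a germ $j$, along the core of $V$, of a symplectic embedding into $\Int M$, such that $j$ is the identity near $0$ and the image of the core meets $L\cup\{0\}$ only at $0$. Pushing the core off $0$ in the direction of $-\rho$ gives a class $[j]\in G(L)$. The differential of $j$ along the core is a loop in $\mathrm{Sp}(4,\R)$, whose class in $\pi_1=\Z$ we call the \emph{index} of $j$. The embedding $j_0$ is a framed loop with $[j_0]=1$.

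Every embedded loop is isotropic. The stabiliser of a non-zero vector in $\mathrm{Sp}(4,\R)$ is connected, and its inclusion is an isomorphism on $\pi_1$. So, by the isotropic neighbourhood theorem, there is a framed loop $j$ with $[j]=w$ and with the same index as $j_0$. For all large $T$, the germ $j$ is defined on $V_T$ and $L\cap j(V_T)=V_T\cap\cone\Lambda$. We set
\[
L[w]=L_{j,T}=\big(L\setminus j(V_T)\big)\cup j(\psi_T(B)).
\]
Every cycle on $L[w]$ can be pushed off the new annulus. Hence $L[w]$ is exact whenever $L$ is.

\subsection{Proof of Proposition \ref{prop:graft}}
Suppose that $w=1$. Remove a short segment around $0$ from the cores of $j$ and $j_0$. The remaining arcs are homotopic relative to their ends in $M\setminus(L\cup\{0\})$. By general position, the two cores are isotopic through loops that are fixed near $0$ and otherwise avoid $L\cup\{0\}$. Since the indices agree, the symplectic frames $dj$ and $dj_0$ can be joined along this isotopy, again relative to a neighbourhood of $0$. The isotropic neighbourhood theorem with parameters now gives a path of framed loops $j_\tau$ from $j_0$ to $j$.

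By compactness there is $T'\ge T$ for which all the $L_{j_\tau,T'}$ are defined. Moreover $L_{j_0,T''}$ is defined for every $T''\ge0$. Varying the two parameters in turn gives Lagrangian isotopies
\[
L_{j,T}\ \simeq\ L_{j,T'}\ \simeq\ L_{j_0,T'}\ \simeq\ L_{j_0,0}=\Phi(L),
\]
where the last equality is Proposition \ref{prop:model}(1). They are supported in an annulus that cuts off the negative end, so they are Hamiltonian. This proves (1).

For (2), identify $j(V_T)$ with $V$ by $j\circ\psi_T$, and let $E=M\setminus(L\cup\Int j(V_T))$. The flow identifies the complement in $V$ of the core and $\cone\Lambda$ with $(\partial V\setminus\cone\Lambda)\times[0,\infty)$. The core has codimension three. Hence $\pi_1(E)\to G(L)$ is an isomorphism. Under it, the loops $t$ and $\mu$ on $\partial V$ represent $w$ and $\mu$.

The complement of $L[w]\cup\{0\}$ is the union of
\[
E\cup(\mathcal N\setminus B)\qquad\text{and}\qquad V\setminus(\Int\mathcal N\cup\{0\}),
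\]
the interior being taken in $V$. Since $\mathcal N\setminus B\cong(0,1]\times(U\setminus\Lambda)$, the first piece deformation retracts onto $E$. The fundamental group of the second is $\langle t,\nu\rangle$. Their intersection is $\partial V\setminus\cone U$ with a collar attached, and has fundamental group $\langle t,\mu\rangle$. Van Kampen's theorem and Proposition \ref{prop:model}(2) give the presentation.

The boundary and the ends of $M$ lie in $E$. The group $\Pi$ of the negative end is generated by loops in $U\setminus\Lambda$, and these can be moved into $E$ along the product $\mathcal N\setminus B$. This gives the compatibility.

Under the hypothesis of (3), the group $\langle t,\mu\rangle$ injects into $G(L)$. By Lemma \ref{lem:proper} it is also a proper subgroup of $\langle t,\nu\rangle$. Thus $G(L[w])$ is the amalgamated product $G(L)*_{\langle t,\mu\rangle}\langle t,\nu\rangle$, in which $\nu\notin G(L)$. \qed

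\subsection{Effectiveness}\label{sec:effective}
We present a smooth map or differential form to an algorithm by a program that computes it, and its derivatives, to any requested accuracy in a finite atlas. A Lagrangian cobordism is presented by a parametrisation of a compact piece outside which it is cylindrical.

The knots $\Lambda_0$ and $\Lambda$, the embedding $j_0$, the function $a$ and the Hamiltonian generating $\Phi$ are chosen once. They can be taken computable, because the conclusions of Proposition \ref{prop:model} survive smooth approximation that keeps the Hamiltonian locally constant near $0$ and near the outer part of $\cone U$. The Lagrangians $L$ to which we apply Proposition \ref{prop:graft} are fixed unions of standard pieces.

From a word in fixed generators of $G(L)$ one computes an embedded loop, and a frame along it with the index of $j_0$. The proof of the neighbourhood theorem by Moser's method then computes $j$ by integrating an explicit vector field. A suitable $T$ is obtained from bounds on the derivatives of $j$ and on the distance from the loop to $L$ outside a neighbourhood of $0$. Thus $L[w]$ is computable from the word. The number $T'$ above is never needed for this.

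\section{Proof of Theorems \ref{thm:main} and \ref{thm:linear}}

Let $\Gamma$, $F$ and $K$ be as in Lemma \ref{lem:wirt}. Place $F$ in the cone over a Darboux ball disjoint from $C$. Take its union with $\cone\Lambda$, and follow this by the Legendrian surgery that forms the connected sum of the two knots. We obtain a connected orientable decomposable cobordism $L_\Gamma$ from $\Lambda$ to $\Lambda\#K$. Both ends are Lagrangian fillable, since $\Lambda$ is. After a dilation, $L_\Gamma$ agrees with $\cone\Lambda$ in $\Omega$. Its group is the amalgamated product
\[
G(L_\Gamma)=\Pi*_{\Z}\Gamma
\]
over the subgroup generated by a meridian.

\begin{lemma}\label{lem:nonreg}
If $w\in[\Gamma,\Gamma]$ has infinite order, then the group of the positive end does not surject onto $G(L_\Gamma[w])$.
\end{lemma}

\begin{proof}
The amalgamated subgroup meets $[\Pi,\Pi]$ and $[\Gamma,\Gamma]$ trivially. By Lemma \ref{lem:mu} and the hypothesis, it therefore contains no non-zero power of $\mu$ or of $w$. By the normal form theorem for amalgamated products, $\mu$ and $w$ generate a free group of rank two. Now apply Parts (2) and (3) of Proposition \ref{prop:graft} with $M=\R^4$.
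\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Gamma$ and $w_k$ from Lemma \ref{lem:group}. Put $\Lambda_-=\Lambda$, $\Lambda_+=\Lambda\#K$, $L_0=L_\Gamma$ and $L_k=L_\Gamma[w_k]$. Part (1) is Proposition \ref{prop:graft}(1). Part (2) follows from Lemmas \ref{lem:nonreg} and \ref{lem:onto}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $\Gamma=\langle a,x\mid xa^3x^{-1}=a^2\rangle$ be the Baumslag--Solitar group \cite{BS}. With $y=ax$, it has the Wirtinger presentation
\[
\langle x,y\mid y=(yx^{-1})^3\,x\,(yx^{-1})^{-3}\rangle .
\]
So $F$ is a disc, and $L=L_\Gamma$ is a decomposable concordance. The element $w=[a,xax^{-1}]$ is non-trivial by Britton's lemma, and $\Gamma$ is torsion-free. By Lemmas \ref{lem:nonreg} and \ref{lem:onto}, the concordance $L'=L[w]$ is not regular.

In a finite quotient of $\Gamma$, the elements $a^2$ and $a^3$ have the same order, so the order of $a$ is prime to $6$. Then $a$ is a power of $a^3$, the element $xax^{-1}$ is a power of $a$, and $w=1$. Finitely generated linear groups are residually finite by Malcev's theorem. Hence every homomorphism from $G(L)$ or $G(L')$ to a linear group kills $w$. Modulo $w$, the relation in Proposition \ref{prop:graft}(2) reads $\mu=\nu$. So $G(L)\to G(L')$ becomes an isomorphism after dividing by the normal closures of $w$.
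\end{proof}

\section{Proof of Theorem \ref{thm:weinstein}}

Take $\Gamma$ and $w_k$ from Lemma \ref{lem:group}. Attach Weinstein $1$- and $2$-handles to $\overline\Omega$ according to a presentation of $\Gamma$, inside a Darboux ball of $\partial\Omega$ disjoint from $C$. By stabilising, we give all attaching circles rotation number zero. The result is a Weinstein domain $M_\Gamma$ with fundamental group $\Gamma$ and symplectically trivial tangent bundle.

\subsection{Part (1)}
The cylinder $L$ over $\Lambda$ in $M_\Gamma\setminus\{0\}$ is tangent to the Liouville field, and $G(L)=\Pi*\Gamma$. Consider the concordances $L[w_k]$. If $k\in\mathcal S$, then $L[w_k]$ is Hamiltonian isotopic to $L$, and so it is regular. If $k\notin\mathcal S$, then $\mu$ and $w_k$ have infinite order and lie in different free factors. Proposition \ref{prop:graft} and Lemma \ref{lem:onto} show that $L[w_k]$ is not regular. \qed

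\subsection{Part (2)}
Let $Q$ and $M$ be obtained from $\overline\Omega$ and $M_\Gamma$, respectively, by attaching a Weinstein handle along $\Lambda$. Put $Y_-=\partial Q$ and $Y_+=\partial M$. Since $\Lambda$ has an orientable filling of genus one, ${\tt rot}(\Lambda)=0$ and ${\tt tb}(\Lambda)=1$. Thus $TM$ is trivial, and $Y_-$ is the $0$-surgery on $\Lambda$. The Seifert longitude lies in $\Pi''$, so $\mu$ has infinite order in $\pi_1(Y_-)$ by Lemma \ref{lem:mu}.

Let $L$ be the union of the cone over $\Lambda$ and the core of the new handle. Then $L\cup\{0\}$ is the skeleton of $Q$, and $G(L)=\pi_1(Y_-)*\Gamma$. Let $Q_\sigma$ be the image of $Q$ under its Liouville flow for time $-\sigma<0$. The complement $M\setminus\Int Q_\sigma$ is a Weinstein cobordism from $Y_-$ to $Y_+$.

The construction of $L[w_k]$ provides a germ of a symplectic embedding $\Psi_k$ along $L\cup\{0\}$, which is the identity near $0$ and takes $L$ to $L[w_k]$. Explicitly, $\Psi_k=j\circ\psi_T\circ\Phi\circ\psi_T^{-1}$ near $V_T\cap\cone\Lambda$, and $\Psi_k$ is the identity along the rest of $L$. For large $\sigma$ put
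\[
X_k=M\setminus\Int\Psi_k(Q_\sigma).
\]
As $Q$ is simply connected, we can add an exact form to the Liouville form $\lambda$ of $M$ so that it equals $(\Psi_k)_*\lambda$ near $\Psi_k(Q_\sigma)$ and is unchanged near $\partial M$. This makes $X_k$ a Liouville cobordism from $Y_-$ to $Y_+$. Increasing $\sigma$ changes it by a homotopy.

Suppose that $k\in\mathcal S$. By Proposition \ref{prop:graft}(1), the germ $\Psi_k$ is isotopic to one that preserves $L$ and is the identity near $0$. The latter restricts to a compactly supported diffeomorphism of the plane $L$, which is isotopic to the identity by Smale's theorem. Using cotangent lifts and the uniqueness of Lagrangian neighbourhoods, we conclude that $\Psi_k$ is isotopic to the inclusion through germs of symplectic embeddings. All these germs are defined on $Q_\sigma$ when $\sigma$ is large. Their complements give a Liouville homotopy from $X_k$ to $M\setminus\Int Q_\sigma$.

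Suppose that $k\notin\mathcal S$. The complement of the skeleton in $Q_\sigma$ is a collar, so $\pi_1(X_k)=G(L[w_k])$. By Proposition \ref{prop:graft}, the map $\pi_1(Y_+)\to\pi_1(X_k)$ is not surjective. Lemma \ref{lem:onto}, applied with the empty Lagrangian, shows that the smooth cobordism $X_k$ carries no Weinstein structure. \qed

\subsection{Part (3)}
We use two results from the literature.
\begin{itemize}
\item There is a closed connected oriented $5$-manifold $N$ such that $N\times[0,1]$ is a Liouville domain \cite{Gei}.
\item Let $n\ge3$. If a Liouville manifold of dimension $2n-2$ has the homotopy type of a CW-complex of dimension at most $n$, then its product with $\C$ is symplectomorphic to a flexible Weinstein manifold \cite[Theorem 1.1]{EOY}.
\end{itemize}

Let $A$ be a four-dimensional Weinstein domain built from the presentation $\langle a,b\mid a^5=b^3=(ab)^2\rangle$ of the binary icosahedral group. It is acyclic. Its universal cover $\widetilde A$ has Euler characteristic $120$, so $H_2(\widetilde A;\mathbb Q)\ne0$. Consider the Liouville domain
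\[
E=(N\times[0,1])\times A\times D^*S^{n-6}
\]
of dimension $2n-2$, with rounded corners, omitting the last factor if $n=6$. The integral homology of $E$ vanishes above degree $n-1$. On the other hand, the cover $\widetilde E$ obtained by replacing $A$ with $\widetilde A$ has $H_{n+1}(\widetilde E;\mathbb Q)\ne0$. Since $E$ has a spine of codimension $n-3\ge3$, its boundary is connected and $\pi_1(\partial E)=\pi_1(E)$.

Apply Theorem \ref{thm:rabin} to $G=\pi_1(E)*P$ and the word $u_k$. Attach Weinstein $1$-handles to $E$ for the additional generators, and Weinstein $2$-handles along isotropic circles for the additional relations. This gives a computable sequence of Liouville domains $E_k$ with $\pi_1(E_k)=G_{u_k}$. The required domains are $E_k\times D^2$.

If $k\in\mathcal S$, then $E_k$ is simply connected and has no homology above degree $n-1$. It therefore has the homotopy type of a complex of dimension at most $n$, and \cite{EOY} applies.

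If $k\notin\mathcal S$, then $\pi_1(\widetilde E)$ is a subgroup of $\pi_1(E_k)$. In the corresponding cover of $E_k$, one component of the preimage of $E$ is $\widetilde E$. Up to homotopy, the cover is obtained from this preimage by attaching cells of dimension at most two. So its homology in degree $n+1$ is non-zero. A Weinstein manifold of dimension $2n$ has the homotopy type of an $n$-dimensional complex, and has no such cover. \qed

\end{document}
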